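\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[round]{natbib}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\MMD}{MMD}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator*{\argmin}{argmin}

\title{Learning Nonparametric Generative Models in Total Variation\\
from Quasi-Polynomially Many Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Generalisation bounds for nonparametric generative models usually hold in a weak metric, such as the maximum mean discrepancy (MMD), or require a sample size exponential in the dimension. We show that a fixed amount of observation noise removes this dilemma. The model consists of all laws of $G(U)+\sigma Z$ on $\R^d$, where $U$ and $Z$ are standard Gaussian, $U$ has any dimension, and $G$ is any $L$-Lipschitz map. We prove that it can be learned to total variation error $\epsilon$ from $\exp(C\lambda\log^4(2\lambda d/\epsilon))$ observations, where $\lambda=\max(1,L^2/\sigma^2)$. No invertibility, convexity or low intrinsic dimension is assumed. The estimator minimises MMD against a learned kernel, and is robust to misspecification and to adversarial outliers. Conversely, $\exp(c\lambda\log^2d)$ observations are necessary when $\sigma\le L\le\sigma d^{1/30}$, and every fixed kernel assigns an exponentially small MMD to some pair of nearly singular laws in the model. We give applications to deep generators, partially observed dynamical systems and likelihood-free Bayesian inference.
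\end{abstract}

\section{Introduction}

Let $y_1,\dots,y_m$ be independent and identically distributed (IID) draws from an unknown probability measure $\Q$ on $\R^d$, with $d$ large. We wish to learn $\Q$ using a generative model of the form
\begin{equation}\label{eq:model}
X=G(U)+\sigma Z,\qquad U\sim\mathcal N(0,I_q),\quad Z\sim\mathcal N(0,I_d),
\end{equation}
where $U$ and $Z$ are independent and unobserved, and $G:\R^q\to\R^d$ is the \emph{generator}. This describes variational auto-encoders, generative adversarial networks (GANs) with instance noise, and scientific simulators whose output is measured with error. We know only that $G$ is Lipschitz. How large must $m$ be before we can build a generator whose output no test can tell apart from a fresh observation?

Existing theory gives two kinds of answer. The first uses a weak metric. \citet{Briol2019} showed that minimum MMD estimators generalise at the rate $m^{-1/2}$ in every dimension and are robust to misspecification. Their error is measured in MMD itself, and a small error in a weak metric need not mean that the distribution has been learned \citep{Arora2017}. They expected Wasserstein analogues of their bounds to depend exponentially on dimension, and left estimators with a learned kernel to future work.

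The second kind of answer uses a strong metric and pays for dimension. For Lipschitz generators on a $q$-dimensional cube, \citet{Schreuder2021} obtain the Wasserstein rate $m^{-1/q}$ when $q\ge3$. \citet{Chae2023} study sieve maximum likelihood with additive Gaussian noise, and their rates are governed by an intrinsic dimension. Smoothing the empirical measure gives an error of order $m^{-1/2}$, with a constant exponential in $d$ \citep{Goldfeld2020}. When the latent dimension is comparable to $d$ and $G$ has no special structure, these bounds all require exponentially many observations.

Sub-exponential bounds are known under further assumptions. \citet{Bai2019} treat invertible and injective networks with a bounded number of parameters. \citet{Gatmiry2025} treat Gaussian mixtures whose mixing measure is covered by a few small balls. The closest work is that of \citet{Baliga2026}, who considers laws with bounded log-density curvature whose Gaussian tilts all have bounded covariance. On that class, the law costs $d^{\Theta(\sqrt d)}$ samples in total variation and the score at a fixed noise level costs $d^{\Theta(\log d)}$. Those laws are approximately determined by their low-order moments. The laws \eqref{eq:model} are not: two of them can share all moments up to order $cd$ and be nearly singular.

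We show that the whole model \eqref{eq:model} can nevertheless be learned in total variation from quasi-polynomially many observations. To our knowledge, no sub-exponential bound was previously available. The paper is organised as follows.
\begin{enumerate}
\item Section \ref{sec:model} defines the model and a minimum MMD estimator in which the kernel is chosen adversarially.
\item Section \ref{sec:behaviour} bounds the metric entropy of the model, uniformly in the latent dimension. This gives a generalisation bound which is robust to misspecification and outliers. A lower bound shows that quasi-polynomial growth is unavoidable.
\item Section \ref{sec:kernel} shows that a bound in a fixed MMD cannot give such a guarantee, whatever the kernel.
\item Section \ref{sec:applications} applies the results to deep generators, state-space models, stochastic differential equations and black-box Bayesian inference.
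\end{enumerate}

\section{The Model and the Minimum Distance Estimator}\label{sec:model}

We write $\gamma_q$ for the standard Gaussian measure on $\R^q$ and $\TV(\P,\Q)=\sup_A|\P(A)-\Q(A)|$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector or the Hilbert--Schmidt norm of a tensor. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\subsection{Lipschitz Generative Models}

Let $\P_G$ be the law of $X$ in \eqref{eq:model}. Our model is
\[
\cP_d(L,\sigma)=\big\{\P_G:\ q\ge1,\ G:\R^q\to\R^d,\ |G(u)-G(u')|\le L|u-u'|\ \text{for all }u,u'\big\},
\]
and its signal-to-noise ratio is
\[
\lambda=\max(1,L^2/\sigma^2).
\]
The latent dimension $q$ is unknown and unrestricted. With $L$ fixed, the signal $G(U)$ may have variance $L^2$ in each of $d$ directions, so the data need not lie near a low-dimensional set.

The model also contains several of its apparent generalisations. The latent law may be any Lipschitz image of a Gaussian, such as the uniform law on a cube. Gaussian noise with unknown covariance $\Sigma\succeq\sigma^2I_d$ is covered by moving the excess noise into the generator, which replaces $L^2$ by $L^2+\|\Sigma\|_{\mathrm{op}}$.

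\subsection{Minimum MMD Estimation with a Learned Kernel}\label{sec:estimator}

For a bounded measurable kernel $k$ with reproducing kernel Hilbert space $\mathcal H_k$, let
\[
\MMD_k(\P,\Q)=\sup_{\|f\|_{\mathcal H_k}\le1}\Big|\int f\,\dd\P-\int f\,\dd\Q\Big|.
\]
Let $\Q^m$ be the empirical measure of the data. Given a finite set $\cC$ of candidate laws and a finite set $\mathcal K$ of kernels, consider
\begin{equation}\label{eq:estimator}
\hat\P\in\argmin_{\P\in\cC}\ \max_{k\in\mathcal K}\ \MMD_k(\P,\Q^m).
\end{equation}
Objectives of this form are used in MMD GANs \citep{Li2017}.

We choose $\cC$ and $\mathcal K$ as follows. Fix an accuracy $\epsilon\in(0,1/2]$ and put $\epsilon'=\epsilon/12$. Take an $\epsilon'$-net of minimal size, in total variation, of the mean-zero members of $\cP_d(L,\sigma)$. Let $\cC$ consist of the translates of its elements by those points of the lattice $(\sigma\epsilon'/\sqrt d)\mathbb Z^d$ which lie within sup-norm distance $7\sigma\sqrt\lambda$ of the coordinatewise median of the data. For each pair of densities $p,p'$ from $\cC$, include in $\mathcal K$ the kernel $1_A(x)1_A(y)$ with $A=\{p>p'\}$.

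With these kernels, \eqref{eq:estimator} is the minimum distance estimator of \citet{Yatracos1985}. Its output is itself a Lipschitz generative model. The main task is to bound the size of the net.

\section{Behaviour of the Estimator}\label{sec:behaviour}

\subsection{Metric Entropy}

The usual way to cover a generative model is to cover its generators. Total variation accuracy would require approximating $G$ to within about $\sigma$, although its typical size is $L\sqrt d$, and this takes exponentially many parameters. Our main result shows that the set of \emph{laws} is much smaller. Proofs are in the supplementary material.

\begin{theorem}[Metric Entropy]\label{thm:entropy}
For all $d\ge1$, $L,\sigma>0$ and $\epsilon\in(0,1/2]$, the set of mean-zero members of $\cP_d(L,\sigma)$ contains an $\epsilon$-net in total variation whose cardinality $N$ satisfies
\[
\log N\le\exp\Big(C\lambda\log^4\frac{2\lambda d}{\epsilon}\Big).
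\]
\end{theorem}

The proof starts from the case of a weak signal. Call a law \emph{$\ell$-generated} if it is the image of a standard Gaussian measure, of any dimension, under an $\ell$-Lipschitz map.

\begin{lemma}[Polynomial Denoising]\label{lem:denoise}
Let $J\ge1$ be an integer and $\ell^2\le1/(16J)$. Let $W\in\R^d$ have an $\ell$-generated law, and let $Y=W+Z$ with $Z\sim\gamma_d$ independent of $W$. There is a polynomial map $v$ of degree at most $J$ such that
\[
\E\big|\E[W\mid Y]-v(Y)\big|^2\le d\,\ell^2\,4^{-J}.
\]
\end{lemma}

We will take $J$ of order $\log(d/\epsilon)$. The total signal variance can then be as large as $d/(16J)$, so the law of $Y$ may still be nearly singular with respect to pure noise. The lemma implies that this law is determined by few moments. Write $M(\mu)=(\int w^\alpha\mu(\dd w))_{|\alpha|\le2J}$ for the vector of moments of total degree at most $2J$.

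\begin{proposition}[Moment Comparison]\label{prop:moments}
Let $\mu,\nu$ be $\ell$-generated laws on $\R^d$ with $\ell^2\le1/(16J)$. Suppose that $\int|w|^2\dd\mu$ and $\int|w|^2\dd\nu$ are at most $B^2$, where $B\ge\max(d,J,5)$. Then
\[
\TV(\mu*\gamma_d,\nu*\gamma_d)^2\le d\,4^{-J}+B^{8J}\,|M(\mu)-M(\nu)|.
\]
\end{proposition}

Such a comparison is false for strong signals, as Section \ref{sec:kernel} shows. To handle them, we condition on a slightly noisy copy $V$ of the latent variable $U$. Given $V$, the remaining signal is weak, so it is described by its conditional moments. As functions of $V$, these moments have been smoothed by the Ornstein--Uhlenbeck semigroup. They are therefore close to polynomials of polylogarithmic degree, however rough $G$ is. The next lemma reduces the number of variables in these polynomials.

\begin{lemma}[Latent Dimension Reduction]\label{lem:reduce}
Let $V\sim\gamma_q$, and let $X$ have a positive conditional density $p_v$ given $V=v$. Let $p$ be its marginal density, and suppose that the mutual information satisfies $I(V;X)\le I_0$. Let $\epsilon\in(0,1/2]$ and $r\ge(I_0+1)^2(8/\epsilon^2)^4$. If $\Pi$ is a $q\times r$ matrix of IID standard Gaussians and $\dd z$ is the uniform probability measure on the unit sphere of $\R^r$, then
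\[
\E\,\TV\Big(p,\int p_{\Pi z}\,\dd z\Big)\le\epsilon.
\]
\end{lemma}

Several tools in these proofs are borrowed. Iterating a Poincar\'e inequality to control polynomials follows \citet{Kothari2017} and \citet{Liu2022}. Polynomial approximation of denoisers is central to \citet{Gatmiry2025} and \citet{Baliga2026}, under different hypotheses. Conditioning on a noisy copy is the basic step of stochastic localisation \citep{Eldan2013}. Lemma \ref{lem:reduce} adapts the random subspace arguments of \citet{Klartag2011} and \citet{Ghazi2018}.

\subsection{Generalisation and Robustness}

The entropy bound gives the following guarantee, in which $\Q$ need not belong to the model.

\begin{theorem}[Generalisation Bound]\label{thm:upper}
Let $\Q$ be any probability measure on $\R^d$. Suppose that $m$ IID points are drawn from $\Q$, after which an adversary replaces at most $\eta m$ of them. Let $\epsilon\in(0,1/2]$, $\delta\in(0,1)$ and
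\[
m\ge\exp\Big(C\lambda\log^4\frac{2\lambda d}{\epsilon}\Big)+\frac{C\log(1/\delta)}{\epsilon^2}.
\]
Then, with probability at least $1-\delta$, the estimator of Section \ref{sec:estimator} satisfies
\[
\TV(\hat\P,\Q)\le3\inf_{\P\in\cP_d(L,\sigma)}\TV(\P,\Q)+3\eta+\epsilon.
\]
\end{theorem}

For fixed $L/\sigma$, any inverse polynomial accuracy is thus reached with $d^{O(\log^3d)}$ observations. The sample size remains quasi-polynomial when $L/\sigma$ is polylogarithmic, and is sub-exponential whenever $L/\sigma\le d^{a}$ for a fixed $a<1/2$. The estimator uses neither $q$ nor $\eta$.

The Lipschitz condition is only needed on a set of high probability. If it holds on a set of latent values of measure $1-\kappa$, Kirszbraun's extension theorem shows that the infimum in Theorem \ref{thm:upper} is at most $\kappa$.

\subsection{A Minimax Lower Bound}

\begin{theorem}[Lower Bound]\label{thm:lower}
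There are absolute constants $c,d_0>0$ with the following property. If $d\ge d_0$, $\sigma\le L\le\sigma d^{1/30}$ and $m\le\exp(c\lambda\log^2d)$, then every estimator $\hat\P$ based on $m$ IID observations satisfies
\[
\sup_{\P\in\cP_d(L,\sigma)}\E_{\P}\,\TV(\hat\P,\P)\ge\tfrac13 .
\]
\end{theorem}

In this range of $L/\sigma$, the least sample size $m^*$ giving worst-case expected error at most $1/4$ therefore obeys
\[
c\,\frac{L^2}{\sigma^2}\log^2d\ \le\ \log m^*\ \le\ C\,\frac{L^2}{\sigma^2}\log^4d .
\]
Up to logarithms, the signal-to-noise ratio takes the place that dimension has in classical nonparametric bounds. The proof uses random polynomials whose degree is just low enough for them to survive the noise. \citet{Baliga2026} uses the same mechanism for noisy scores.

\section{The Limits of a Fixed Kernel}\label{sec:kernel}

One might hope to obtain Theorem \ref{thm:upper} from the dimension-free MMD bound of \citet{Briol2019} by choosing a good kernel in advance. This is not possible.

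\begin{proposition}[Fixed Kernels]\label{prop:kernel}
There are absolute constants $L_0,c,d_0>0$ with the following property. For every $d\ge d_0$ and every bounded measurable kernel $k$ on $\R^d$, there are $\P,\P'\in\cP_d(L_0,1)$ with the same moments up to order $cd$ such that
\[
\TV(\P,\P')\ge0.99,\qquad \MMD_k(\P,\P')\le e^{-cd}\sup_x\sqrt{k(x,x)}.
\]
\end{proposition}

An MMD error of order $m^{-1/2}$ thus gives no uniform control of total variation on the model until $m$ is exponential in $d$. This holds for every lengthscale, every mixture of kernels and every pretrained feature map. The construction is a continuous version of a low-density code, in the spirit of the pseudorandom generators used by \citet{Chen2022}.

\section{Applications}\label{sec:applications}

\subsection{Deep Generators}

Consider a feed-forward network with $1$-Lipschitz activations, in which the product of the spectral norms of the weight matrices is at most $L$. Theorem \ref{thm:upper} applies to all such networks at once, with a sample size that does not depend on width, depth or latent dimension. If the observations are noise-free, we may add Gaussian noise ourselves and learn the smoothed law.

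\subsection{State-Space Models and Stochastic Differential Equations}

Let $h_0$ be fixed, let $u_t,z_t$ be independent standard Gaussian vectors, and let
\[
h_t=F_t(h_{t-1},u_t),\qquad x_t=O_t(h_t)+\sigma z_t\in\R^s,\qquad t=1,\dots,T.
\]
Suppose that each $O_t$ is $1$-Lipschitz and that $|F_t(h,u)-F_t(h',u')|\le a|h-h'|+|u-u'|$ with $a<1$. By Young's convolution inequality, the map $(u_t)_t\mapsto(O_t(h_t))_t$ is Lipschitz with $L=1/(1-a)$. For fixed $a$ and $\sigma$, the law of the entire observed path can therefore be learned in total variation from $\exp(O(\log^4(2sT/\epsilon)))$ trajectories. The maps $F_t,O_t$ and the dimension of the hidden state are all unknown.

Similarly, consider the Euler scheme with step $\Delta$ for $\dd h=b(t,h)\dd t+\dd B$ on $[0,T]$, started at a fixed point and observed through $\dd x=O(h)\dd t+\sigma\,\dd B'$. Here $B,B'$ are independent Brownian motions, $b$ is $K$-Lipschitz in $h$ and $O$ is $1$-Lipschitz. The normalised observed increments are $\sqrt\Delta\,O(h_j)+\sigma z_j$. Gr\"onwall's inequality gives $L\le Te^{KT}$ for every step size and every hidden dimension.

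\subsection{Likelihood-Free Bayesian Inference}

The posterior mean is the optimal summary statistic for approximate Bayesian computation under quadratic loss \citep{Fearnhead2012}. Learning it from simulations is a nonparametric regression problem in the dimension of the data.

\begin{corollary}[Learning Posterior Means]\label{cor:posterior}
Let $\theta\sim\gamma_p$ and $X=G(\theta,U)+\sigma Z\in\R^d$, where $\theta,U,Z$ are independent standard Gaussian vectors and $G$ is an unknown map which is jointly $L$-Lipschitz. Let $\epsilon\in(0,1/2]$ and $\delta\in(0,1)$. From
\[
n\ge\exp\Big(C\lambda\log^4\frac{2\lambda(p+d)}{\epsilon}\Big)\log\frac e\delta
\]
IID copies of $(\theta,X)$, one can construct a function $\hat s$ such that, with probability at least $1-\delta$,
\[
\E_X\big|\hat s(X)-\E[\theta\mid X]\big|^2\le\epsilon^2.
\]
\end{corollary}

The error is summed over all $p$ coordinates. The procedure does not use the code, gradients or random seeds of the simulator.

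\section{Conclusion}

Lipschitz generative models with a fixed level of observation noise have quasi-polynomial sample complexity in total variation, whatever their latent dimension. A minimum MMD estimator with a learned kernel attains such a bound and is robust.

Two limitations remain. The bounds on $\log m^*$ differ by a factor of $\log^2d$, and we do not know the correct power of the logarithm. The results are also purely statistical. The estimator searches a very large net, the constants have not been optimised, and we make no claim about gradient-based training. It would be useful to identify broad classes of generators for which a comparable bound can be attained efficiently.

\clearpage
\appendix
\begin{center}{\Large\bf Supplementary Material}\end{center}

Appendix \ref{app:upper} proves the upper bounds and Appendix \ref{app:lower} the lower bounds. By rescaling, we take $\sigma=1$ throughout, so that $L^2\le\lambda$. We use the following standard facts.
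\begin{itemize}
\item \emph{Poincar\'e inequality and concentration.} If $W$ has an $\ell$-generated law, then $\Var g(W)\le\ell^2\E|\nabla g(W)|^2$ for smooth square-integrable $g$. Each coordinate satisfies $\Pr(|W_a-\E W_a|>t)\le2e^{-t^2/(2\ell^2)}$.
\item \emph{The I-MMSE identity} \citep{Guo2005}. Let $W\sim\mu$ have a finite second moment, and put $Y_t=\sqrt t\,W+Z$ and $\mmse_\mu(t)=\E|W-\E[W\mid Y_t]|^2$. Then $I(W;Y_1)=\frac12\int_0^1\mmse_\mu(t)\,\dd t$.
\item \emph{Hypercontractivity} \citep{Nelson1973}. If $V,V'$ are jointly Gaussian standard vectors with cross-covariance $\rho I$, then $\E[g(V)g(V')]\le\|g\|_{1+|\rho|}^2$ for $g\ge0$.
\end{itemize}

\section{Proofs of the Upper Bounds}\label{app:upper}

\subsection{Proof of Lemma \ref{lem:denoise}}

\emph{Step 1: Appell polynomials.} Define symmetric tensors $A_j(w)$ and $H_j(z)$ of order $j$ by the expansions at $\xi=0$
\[
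\frac{e^{\langle\xi,w\rangle}}{\E e^{\langle\xi,W\rangle}}=\sum_{j\ge0}\langle A_j(w),\xi^{\otimes j}\rangle,
\qquad
e^{\langle\xi,z\rangle-|\xi|^2/2}=\sum_{j\ge0}\frac1{j!}\langle H_j(z),\xi^{\otimes j}\rangle .
\]
Their entries are polynomials, $A_0=1$, and $\E A_j(W)=0$ for $j\ge1$. If $T$ is a symmetric tensor of order $j$ with slices $T_1,\dots,T_d$, then $\partial_a\langle A_j,T\rangle=\langle A_{j-1},T_a\rangle$. The Poincar\'e inequality and induction give
\[
\E\langle A_j(W),T\rangle^2\le\ell^2\sum_a\E\langle A_{j-1}(W),T_a\rangle^2\le\ell^{2j}|T|^2 .
\]
By duality, $|\E[g(W)A_j(W)]|\le\ell^j(\Var g(W))^{1/2}$ for scalar $g$ and $j\ge1$. Apply the Poincar\'e inequality once more and sum squares over entries. For smooth square-integrable tensor-valued $g$, this gives
\begin{equation}\label{eq:appell}
\big|\E[g(W)\otimes A_j(W)]\big|\le\ell^{j+1}\big(\E|\nabla g(W)|^2\big)^{1/2},\qquad j\ge1 .
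\end{equation}

\emph{Step 2: functions orthogonal to polynomials.} Suppose that $\|\phi\|^2:=\E\phi(Y)^2$ is finite and that $\phi(Y)$ is orthogonal to every polynomial in $Y$ of degree at most $J$. Put $f(w)=\E\phi(w+Z)$. Since $\phi(w_0+\cdot)\in L^2(\gamma_d)$ for some $w_0$, the function $f$ is finite and smooth everywhere, and $\nabla^jf(w)=\E[\phi(w+Z)H_j(Z)]$. Parseval's identity for Hermite polynomials, applied conditionally on $W$, gives
\begin{equation}\label{eq:parseval}
b_j:=\big(\E|\nabla^jf(W)|^2\big)^{1/2}\le\sqrt{j!}\,\|\phi\| .
\end{equation}
We claim that
\begin{equation}\label{eq:b1}
b_1\le\sqrt{2J}\,2^{-J}\|\phi\| .
\end{equation}

The product of the two generating functions in Step 1 depends on $(w,z)$ only through $w+z$. Hence the symmetrisation of $\sum_{j=0}^nH_j(Z)\otimes A_{n-j}(W)/j!$ is a polynomial in $Y$ of degree $n$. For $1\le n\le J$ it is orthogonal to $\phi(Y)$, so
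\[
\frac{1}{n!}\E\nabla^nf(W)=-\sum_{j=0}^{n-1}\frac1{j!}\,\mathrm{Sym}\,\E\big[\nabla^jf(W)\otimes A_{n-j}(W)\big].
\]
The Poincar\'e inequality gives $b_n\le|\E\nabla^nf(W)|+\ell b_{n+1}$. Symmetrisation does not increase the norm. Using \eqref{eq:appell} and $n!/j!\le J^{n-j}$, we obtain
\[
b_n\le\ell b_{n+1}+\sum_{j=0}^{n-1}J^{n-j}\ell^{n-j+1}b_{j+1}.
\]
Set $\beta_n=b_nJ^{-n/2}$ and $\vartheta=\ell\sqrt J\le1/4$. The last inequality becomes
\[
\beta_n\le\vartheta\beta_{n+1}+\sum_{i=1}^n\vartheta^{n-i+2}\beta_i,\qquad1\le n\le J .
\]
Let $\beta_*=\max_{1\le n\le J+1}2^{-n}\beta_n$, which is finite by \eqref{eq:parseval}. For $n\le J$,
\[
2^{-n}\beta_n\le\Big(2\vartheta+\frac{\vartheta^2}{1-\vartheta/2}\Big)\beta_*\le\tfrac47\beta_* .
\]
The maximum is therefore attained at $n=J+1$, and so $\beta_1\le2^{-J}\beta_{J+1}$. By \eqref{eq:parseval}, $\beta_{J+1}^2\le(J+1)!\,J^{-J-1}\|\phi\|^2\le2\|\phi\|^2$. This proves \eqref{eq:b1}.

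\emph{Step 3: the denoiser.} Let $v_a(Y)$ be the orthogonal projection of $W_a$ onto the polynomials in $Y$ of degree at most $J$. Apply Step 2 to $\phi(Y)=\E[W_a\mid Y]-v_a(Y)$. Since $\E f(W)=0$,
\[
\|\phi\|^2=\E[W_a\phi(Y)]=\mathrm{Cov}(W_a,f(W))\le\ell^2b_1\le\ell^2\sqrt{2J}\,2^{-J}\|\phi\| .
\]
As $\ell\sqrt{2J}\le1$, we get $\|\phi\|\le\ell\,2^{-J}$. Summing squares over $a$ proves the lemma. \qed

\subsection{Proof of Proposition \ref{prop:moments}}

Fix $t\in(0,1]$. For a polynomial map $v$ of degree at most $J$, let
\[
g_v(w)=\E\sum_a\big(w_a-v_a(\sqrt t\,w+Z)\big)^2,\qquad R_\mu(v)=\int g_v\,\dd\mu ,
\]
and let $v_\mu$ minimise $R_\mu$. Define $R_\nu$ and $v_\nu$ in the same way. Apply Lemma \ref{lem:denoise} to $\sqrt t\,W$, whose law is $\sqrt t\,\ell$-generated, and divide by $t$. This gives
\begin{equation}\label{eq:polyrisk}
R_\mu(v_\mu)\le\mmse_\mu(t)+d\,4^{-J},\qquad R_\nu(v_\nu)\le\mmse_\nu(t)+d\,4^{-J}.
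\end{equation}

We next bound the coefficients of $g_v$ for $v\in\{v_\mu,v_\nu\}$. Under the corresponding law, $v(Y_t)$ is an orthogonal projection of $W$, so its second moment is at most $B^2$. Hence there is a point $w_0$ such that $F(z)=v(\sqrt t\,w_0+z)$ satisfies
\[
|w_0|^2+\|F\|^2_{L^2(\gamma_d)}\le2B^2 .
\]
Let $w\in\mathbb C^d$ with $|w_a|=1$ for all $a$, and put $\zeta=\sqrt t\,(w-w_0)$. Then $|\zeta|\le\sqrt d+\sqrt2B\le2B$. On polynomials of degree at most $J$, the Hermite expansion shows that the directional derivative $\partial_\zeta$ has $L^2(\gamma_d)$ operator norm at most $|\zeta|\sqrt J\le B^2$. By Taylor's formula,
\[
\|F(\zeta+\cdot)\|_{L^2(\gamma_d)}\le\sum_{j=0}^J\frac{B^{2j}}{j!}\sqrt2B\le4B^{2J+1}.
\]
Therefore $|g_v(w)|\le(5B^{2J+1})^2\le B^{8J}$. By Parseval's identity on the torus, the vector of monomial coefficients of $g_v$ has norm at most $B^{8J}$. Since $g_v$ has degree at most $2J$,
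\[
|R_\mu(v)-R_\nu(v)|\le\kappa:=B^{8J}|M(\mu)-M(\nu)|,\qquad v\in\{v_\mu,v_\nu\}.
\]
It follows that
\[
R_\nu(v_\mu)\le R_\mu(v_\mu)+\kappa\le R_\mu(v_\nu)+\kappa\le R_\nu(v_\nu)+2\kappa .
\]
Use $v_\mu$ as an estimator under the mixture $\bar\mu=(\mu+\nu)/2$. By \eqref{eq:polyrisk},
\[
\mmse_{\bar\mu}(t)\le\tfrac12\mmse_\mu(t)+\tfrac12\mmse_\nu(t)+d\,4^{-J}+\kappa .
\]

Finally, let $S$ be a fair coin, and draw $W$ from $\mu$ or $\nu$ according to $S$. The I-MMSE identity gives
\[
I(S;Y_1)=I(W;Y_1)-I(W;Y_1\mid S)\le\tfrac12(d\,4^{-J}+\kappa).
\]
By Pinsker's inequality, $I(S;Y_1)\ge\frac12\TV(\mu*\gamma_d,\nu*\gamma_d)^2$. \qed

\subsection{Proof of Lemma \ref{lem:reduce}}

Put $\kappa=\epsilon^2/8$ and $H=(I_0+1)/\kappa$, so that $H/\sqrt r\le\kappa\le1/32$. Define
\[
g_x(v)=\frac{p_v(x)}{p(x)}\,1\Big\{\frac{p_v(x)}{p(x)}\le e^H\Big\},\qquad
a_x=\int g_x\,\dd\gamma_q\le1,\qquad S_x=\int g_x(\Pi z)\,\dd z .
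\]
The random variable $\log(p_V(X)/p(X))$ has mean at most $I_0$, and its negative part has mean at most $1/e$. Markov's inequality gives
\[
\int(1-a_x)p(x)\,\dd x=\Pr\Big(\log\frac{p_V(X)}{p(X)}>H\Big)\le\kappa .
\]

For unit vectors $z,z'$, the vectors $\Pi z$ and $\Pi z'$ are standard Gaussian with cross-covariance $\rho I_q$, where $\rho=\langle z,z'\rangle$. Hence $\E S_x=a_x$. Since $\int g_x^{1+|\rho|}\dd\gamma_q\le e^{H|\rho|}$, hypercontractivity gives $\E S_x^2\le\E e^{2H|\rho|}$, where $z,z'$ are now independent and uniform. We have $\E\rho^2=1/r$ and $\E e^{s\rho}\le e^{s^2/(2r)}$. By $e^y-1\le ye^y$ and the Cauchy--Schwarz inequality,
\[
\E e^{2H|\rho|}-1\le\frac{2H}{\sqrt r}\big(2e^{8H^2/r}\big)^{1/2}\le4\kappa .
\]
Thus $\E(1-S_x)^2\le4\kappa+2(1-a_x)$. Since $\int p_{\Pi z}(x)\,\dd z\ge S_x\,p(x)$,
\[
\E\,\TV\Big(p,\int p_{\Pi z}\,\dd z\Big)\le\int\E(1-S_x)_+\,p(x)\,\dd x\le\sqrt{6\kappa}\le\epsilon .
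\]
This proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm:entropy}}

We construct a $14\epsilon$-net, which suffices after changing $C$. Set
\begin{gather*}
J=\Big\lceil\log_2\frac{\sqrt d}{\epsilon}\Big\rceil,\qquad
\tau=\frac1{16\lambda J},\qquad
B=\frac{5\lambda Jd}{\epsilon},\qquad
\kappa=\epsilon^2B^{-8J},\\
D=\Big\lceil\frac1\tau\log\frac{5B^{2J}}{\kappa^2}\Big\rceil,\qquad
r=\big\lceil(\lambda d+1)^2(8/\epsilon^2)^4\big\rceil .
\end{gather*}
None of these depends on the generator or its latent dimension. With $\Lambda=\log(2\lambda d/\epsilon)$, each of $J$, $\log B$ and $\log r$ is at most $C\Lambda$, and $D\le C\lambda\Lambda^3$.

\emph{Step 1: conditioning.} Let $G:\R^q\to\R^d$ be $L$-Lipschitz with $\E G(U)=0$. Then $\E|G(U)|^2\le\lambda d$. Write $U=\sqrt{1-\tau}\,V+\sqrt\tau\,V'$, with $V,V'$ independent and standard Gaussian. Let $\mu_v$ be the law of $G(U)$ given $V=v$. Every $\mu_v$ is $\ell$-generated with $\ell^2=\lambda\tau=1/(16J)$, and
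\[
\P_G=\int\mu_v*\gamma_d\ \gamma_q(\dd v).
\]
By data processing and the I-MMSE identity, $I(V;X)\le I(G(U);X)\le\lambda d$.

\emph{Step 2: the conditional moments are nearly polynomial.} Gaussian concentration gives $\E G_a(U)^{4J}\le2(2J)!\,(2\lambda)^{2J}\le(4\lambda J)^{2J}$. By Minkowski's inequality,
\[
\sum_{|\alpha|\le2J}\E\big(G(U)^\alpha\big)^2\le\E\big(1+|G(U)|^2\big)^{2J}\le(1+4\lambda Jd)^{2J}\le B^{2J}.
\]
The function $v\mapsto M(\mu_v)$ is obtained from $(G^\alpha)_{|\alpha|\le2J}$ by the Ornstein--Uhlenbeck operator, which multiplies Hermite components of degree $j$ by $(1-\tau)^{j/2}$. Its Hermite truncation $\tilde M$ at degree $D$ therefore satisfies
\[
\E|\tilde M(V)|^2\le B^{2J},\qquad \E|M(\mu_V)-\tilde M(V)|^2\le e^{-\tau D}B^{2J}\le\kappa^2/5 .
\]

\emph{Step 3: restriction.} Let $\Pi$ be as in Lemma \ref{lem:reduce}. For every unit vector $z$ we have $\Pi z\sim\gamma_q$. By Lemma \ref{lem:reduce}, Step 2 and Markov's inequality, each of the following fails with probability at most $1/5$:
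\begin{align}
\TV\Big(\P_G,\int\mu_{\Pi z}*\gamma_d\,\dd z\Big)&\le5\epsilon,\label{eq:a}\\
\int|M(\mu_{\Pi z})-\tilde M(\Pi z)|^2\dd z&\le\kappa^2,\label{eq:b}\\
\int|\tilde M(\Pi z)|^2\dd z&\le5B^{2J},\label{eq:c}\\
\iint|w|^2\mu_{\Pi z}(\dd w)\,\dd z&\le5\lambda d.\label{eq:d}
\end{align}
Fix a matrix $\Pi$ for which all four hold, and define $F_G(z)=\tilde M(\Pi z)$. This is a vector of polynomials of degree at most $D$ in $r$ variables. As $G$ varies, $F_G$ lies in the ball of radius $\sqrt5B^J$ of one fixed subspace of vector-valued $L^2(\dd z)$. The dimension of this subspace is
\[
K\le(d+1)^{2J}(r+1)^D\le\exp(C\lambda\Lambda^4).
\]

\emph{Step 4: $F_G$ determines $\P_G$.} Let $G'$ be another such generator, with its own latent dimension, conditional laws $\mu'_v$ and matrix $\Pi'$. Suppose that $\|F_G-F_{G'}\|_{L^2(\dd z)}\le\kappa$. By \eqref{eq:b},
\[
\int|M(\mu_{\Pi z})-M(\mu'_{\Pi'z})|\,\dd z\le3\kappa .
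\]
By \eqref{eq:d}, both conditional laws have second moment at most $B^2$, except on a set of $z$ of measure at most $10\lambda d/B^2\le2\epsilon$. Apply Proposition \ref{prop:moments} outside this set and use Jensen's inequality:
\[
\int\TV(\mu_{\Pi z}*\gamma_d,\ \mu'_{\Pi'z}*\gamma_d)\,\dd z
\le2\epsilon+\big(d\,4^{-J}+3\kappa B^{8J}\big)^{1/2}\le4\epsilon .
\]
Together with \eqref{eq:a} for both generators, this gives $\TV(\P_G,\P_{G'})\le14\epsilon$.

\emph{Step 5: counting.} The ball in Step 3 is covered by at most $(1+4\sqrt5B^J/\kappa)^K$ sets of diameter $\kappa$. For each set that contains some $F_G$, select one such $G$. By Step 4, the selected laws form a $14\epsilon$-net. The logarithm of its cardinality is at most $CK\Lambda^2\le\exp(C\lambda\Lambda^4)$. \qed

\subsection{Proof of Theorem \ref{thm:upper}}

Let $\omega$ denote the infimum in the statement. We may assume that $\omega+\eta<1/3$, since the bound is trivial otherwise. Choose $\P$ in the model with $\TV(\P,\Q)\le\omega+\epsilon'$, and let $\bar x$ be its mean. Each coordinate has variance at most $2\lambda$ under $\P$. Hence the sets $E_a=\{x:|x_a-\bar x_a|>6\sqrt\lambda\}$ satisfy $\P(E_a)\le1/18$.

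Let $\cC^+$ consist of the translates of the net by all lattice points within sup-norm distance $13\sqrt\lambda$ of $\bar x$. Let $\mathcal A$ consist of the sets $E_a$ and the sets $\{p>p'\}$ for densities $p,p'$ from $\cC^+$. This family is deterministic, and Theorem \ref{thm:entropy} gives $\log|\mathcal A|\le\exp(C\lambda\log^4(2\lambda d/\epsilon))$. Apply Hoeffding's inequality to the uncorrupted sample and take a union bound. With probability at least $1-\delta$, the corrupted empirical measure satisfies
\[
\max_{A\in\mathcal A}|\Q^m(A)-\Q(A)|\le\epsilon'+\eta .
\]
We work on this event.

Since $\epsilon'\le1/24$, we have $\Q^m(E_a)\le\frac1{18}+\frac13+2\epsilon'<\frac12$. The median is therefore within sup-norm distance $6\sqrt\lambda$ of $\bar x$. It follows that $\cC\subset\cC^+$, and that the lattice point nearest to $\bar x$ is among those used in $\cC$. Translation by $h$ moves any member of the model by at most $|h|/2$ in total variation. So some $\P^*\in\cC$ has $\TV(\P^*,\Q)\le\omega+3\epsilon'$.

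Write $\mathsf d=\max_{k\in\mathcal K}\MMD_k$. For the kernel $1_A(x)1_A(y)$, the MMD is the absolute difference of the probabilities of $A$. Thus $\mathsf d\le\TV$, with equality on $\cC\times\cC$. By the definition of $\hat\P$,
\[
\TV(\hat\P,\P^*)=\mathsf d(\hat\P,\P^*)\le2\,\mathsf d(\P^*,\Q^m)\le2\TV(\P^*,\Q)+2\epsilon'+2\eta .
\]
Hence $\TV(\hat\P,\Q)\le3\omega+2\eta+11\epsilon'$, which proves the claim. \qed

\subsection{Proof of Corollary \ref{cor:posterior}}

Replace each simulated $\theta$ by $\theta'=\theta+Z'$, with $Z'\sim\gamma_p$ independent of everything else. Then $\E[\theta'\mid X]=\E[\theta\mid X]$, and the law $\P$ of $(\theta',X)$ belongs to $\cP_{p+d}(\sqrt{2\lambda},1)$. Put $R^2=48p^2/\epsilon^2$ and $\kappa=\epsilon^2/(32R^2)$. By Theorem \ref{thm:upper}, $\TV(\hat\P,\P)\le\kappa$ with probability at least $1-\delta$.

Let $\pi$ be the projection onto the centred ball of radius $R$, and let $\hat s(x)$ be the mean of $\pi(\theta')$ given $X=x$ under $\hat\P$. Let $t(x)$ be the total variation distance between the conditional laws of $\theta'$ given $X=x$ under $\P$ and $\hat\P$. Then $\E\,t(X)\le2\kappa$, so
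\[
\E\big|\hat s(X)-\E[\pi(\theta')\mid X]\big|^2\le4R^2\,\E\,t(X)^2\le\epsilon^2/4 .
\]
Also $\E|\theta'-\pi(\theta')|^2\le\E|\theta'|^4/R^2\le12p^2/R^2=\epsilon^2/4$. Jensen's inequality and the triangle inequality complete the proof. \qed

\section{Proofs of the Lower Bounds}\label{app:lower}

\subsection{Proof of Theorem \ref{thm:lower}}

All limits are as $d\to\infty$, uniformly in $1\le\lambda=L^2\le d^{1/15}$. Put
\[
q=\lfloor d/2\rfloor,\qquad D=\Big\lfloor\frac{\lambda\log q}{16}\Big\rfloor,\qquad N=\binom qD .
\]
For large $d$ we have $1\le D\le q^{1/10}$ and $\sqrt N\ge(q/D)^{D/2}\ge\exp(c\lambda\log^2d)$. We may therefore assume that $m\le\sqrt N$.

Define $\psi:\R^q\to\R^N$ by $\psi_S(u)=N^{-1/2}\prod_{i\in S}u_i$, where $S$ ranges over subsets of size $D$. Let $\pi$ be the projection onto the centred ball of radius $R=\sqrt{q(1+1/D)}$. For a $q\times N$ matrix $\Xi$ of IID standard Gaussians, set
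\[
h_\Xi(u)=q^{-1/4}\,\Xi\,\psi(\pi(u)),\qquad G_\Xi(u)=\big(Lu/2,\ h_\Xi(u)\big),
\]
with one further zero coordinate if $d$ is odd. Write $\P_\Xi$ for the corresponding law.

\emph{Step 1: the generator is Lipschitz.} Let $T(w,u_1,\dots,u_D)$ be the multilinear form, symmetric in $u_1,\dots,u_D$, with $T(w,u,\dots,u)=\langle w,\Xi\psi(u)\rangle$. At fixed unit vectors it is a centred Gaussian variable. By the Cauchy--Schwarz inequality, its variance is at most $1/(N\,D!)\le2q^{-D}$.

The unit sphere of $\R^q$ has a $1/(2D+2)$-net with at most $(9D)^q$ points. The supremum $\|T\|$ over unit vectors is at most twice the maximum of $|T|$ over the $(D+1)$-fold product of this net. A union bound gives $\|T\|\le CDq^{(1-D)/2}$ with probability $1-o(1)$. On this event, $h_\Xi$ has Lipschitz constant at most
\[
q^{-1/4}DR^{D-1}\|T\|\le CD^2q^{-1/4}\le1/2,
\]
and so $\P_\Xi\in\cP_d(L,1)$.

\emph{Step 2: two generators with the same data.} Let $U_1,\dots,U_m$ be the latent variables of the sample. Let $P$ be the orthogonal projection of $\R^N$ onto the span of the vectors $\psi(\pi(U_i))$. With $\tilde\Xi$ an independent copy of $\Xi$, put $\Xi'=\Xi P+\tilde\Xi(I-P)$. This is again a standard Gaussian matrix independent of the latent variables and the noise, and $G_{\Xi'}(U_i)=G_\Xi(U_i)$ for all $i$. Both generators thus produce the same sample, and every estimator satisfies
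\begin{equation}\label{eq:twopoint}
2\,\E\,\TV(\hat\P,\P_\Xi)\ge\E\,\TV(\P_\Xi,\P_{\Xi'}).
\end{equation}

\emph{Step 3: their conditional means differ.} Let $X_1=LU/2+Z_1$ be the first block of a fresh observation. Given $X_1$, the vector $U$ has law $\mathcal N(\bar U,\tau I_q)$, where $\tau=1/(1+\lambda/4)$ and $\bar U\sim\mathcal N(0,(1-\tau)I_q)$. Put $s=(1-\tau)^D$, so that $s\ge e^{-4D/\lambda}\ge q^{-1/4}$. We have $\E[\psi(U)\mid X_1]=\psi(\bar U)$ and
\[
\E\,\psi(\bar U)\psi(\bar U)^\top=\frac sNI_N,\qquad
\E|\psi(\bar U)|^4=s^2\,\E\,3^{|S\cap S'|}\le s^2(1+2D/q)^D,
\]
where $S,S'$ are independent uniform subsets of size $D$. It follows that $|\psi(\bar U)|^2/s\to1$ in probability, and that $\E|P\psi(\bar U)|^2\le sm/N=o(s)$.

Let $\bar\psi=\E[\psi(\pi(U))\mid X_1]$. By homogeneity, $|\psi(\pi(u))-\psi(u)|\le|\psi(u)|\,1\{|u|>R\}$. The Cauchy--Schwarz and Chebyshev inequalities give
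\[
\E|\bar\psi-\psi(\bar U)|\le\Pr(|U|>R)^{1/2}\le(2D^2/q)^{1/2}=o(\sqrt s).
\]
Therefore $|(I-P)\bar\psi|^2/s\to1$ in probability. Given $X_1$, the means of the second block under $\P_\Xi$ and $\P_{\Xi'}$ differ by
\[
\Delta=q^{-1/4}(\Xi-\tilde\Xi)(I-P)\bar\psi .
\]
The matrix $\Xi-\tilde\Xi$ is independent of $(P,\bar\psi)$, so $|\Delta|^2/(2s\sqrt q)\to1$ in probability. In particular, $|\Delta|\to\infty$ in probability.

\emph{Step 4: conclusion.} Suppose that $h_\Xi$ and $h_{\Xi'}$ are both $1/2$-Lipschitz. Given $X_1$, the Poincar\'e inequality shows that the component of the second block in the direction of $\Delta$ has variance at most $2$ under either law. Threshold this component midway between its two means. Since $X_1$ has the same law in both cases, Chebyshev's inequality gives
\[
\TV(\P_\Xi,\P_{\Xi'})\ge\E_{X_1}\big(1-16/|\Delta|^2\big)_+ .
\]
The right-hand side of \eqref{eq:twopoint} therefore tends to $1$. As $\P_\Xi$ belongs to the model with probability $1-o(1)$, the worst-case risk is at least $1/2-o(1)$. \qed

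\subsection{Proof of Proposition \ref{prop:kernel}}

Let $N=2\lfloor d/4\rfloor$. We use the first $2N$ coordinates and let the others be pure noise. We need the standard existence of unique-neighbour expanders, which follows from the expansion of random biregular bipartite graphs \citep{Sipser1996}. There are absolute constants $\Delta$ and $\alpha>0$ such that, for every large even $N$, some $N\times(N/2)$ zero-one matrix $A$ has the following properties. Each row and column contains at most $\Delta$ ones. For every nonempty set of at most $\alpha N$ rows, some column has exactly one nonzero entry in those rows. Consequently,
\begin{equation}\label{eq:dual}
\chi\in\mathbb Z^N\setminus\{0\}\ \text{ and }\ A^\top\chi=0\quad\Longrightarrow\quad|\operatorname{supp}\chi|>\alpha N .
\end{equation}

Let $\mathbb T=\R/\mathbb Z$. For a constant $K$ chosen below, define $e:\mathbb T^N\to\R^{2N}$ by $e(\vartheta)=K(\cos2\pi\vartheta_j,\sin2\pi\vartheta_j)_{j\le N}$. Let $\P_*$ be the law of $e(\vartheta)+Z$ with $\vartheta$ uniform on $\mathbb T^N$. For $b\in\mathbb T^N$, let $\P_b$ be the law of $e(A\omega+b)+Z$ with $\omega$ uniform on $\mathbb T^{N/2}$. The Gaussian distribution function is $1$-Lipschitz and $\|A\|_{\mathrm{op}}\le\Delta$, so all these laws belong to $\cP_d(L_0,1)$ with $L_0=2\pi K\Delta$.

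\emph{Moments.} By \eqref{eq:dual}, any set of at most $\alpha N$ coordinates of $A\omega+b$ is independent and uniform. Hence $\P_b$ and $\P_*$ have the same moments up to order $\alpha N$.

\emph{Total variation.} Give $\mathbb T^N$ the metric $|e(\vartheta)-e(\vartheta')|/K$. For $\zeta\in(0,1)$, the coset $\{A\omega+b\}$ has a $\zeta\sqrt N$-net of size at most $(C\Delta/\zeta)^{N/2}$. A ball of radius $2\zeta\sqrt N$ has measure at most $(C\zeta)^N$. For a small enough absolute constant $\zeta$, a uniform point is therefore at distance at least $\zeta\sqrt N$ from the coset with probability at least $1-2^{-N}$.

Take $K=5/\zeta$. The noise in $\R^{2N}$ has norm at most $2\sqrt N$ with probability $1-o(1)$. The $2\sqrt N$-neighbourhood of the image of the coset under $e$ thus has probability $1-o(1)$ under $\P_b$ and $o(1)$ under $\P_*$, uniformly in $b$.

\emph{MMD.} The laws $\mathcal N(x,I_2)$ with $|x|=K$ all dominate one measure of some mass $\kappa>0$, which is an absolute constant. The conditional expectation operator from one noisy coordinate pair to its angle therefore has squared $L^2$ norm at most $1-\kappa$ on mean-zero functions. Its tensor power preserves the Hoeffding decomposition, and has squared norm at most $(1-\kappa)^{|S|}$ on the component indexed by $S$.

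For bounded $\phi$, put $f(\vartheta)=\E\phi(e(\vartheta)+Z)$. If $b$ is uniform, Parseval's identity and \eqref{eq:dual} give
\[
\E_b\Big(\int\phi\,\dd\P_b-\int\phi\,\dd\P_*\Big)^2
=\sum_{\chi\ne0,\ A^\top\chi=0}|\hat f(\chi)|^2
\le(1-\kappa)^{\alpha N}\int\phi^2\,\dd\P_* .
\]
The kernel mean embedding of $\P_b-\P_*$ is continuous in $b$, so these embeddings lie in a separable subspace of $\mathcal H_k$. Sum the last inequality over an orthonormal basis $(\phi_i)$ of this subspace, and use $\sum_i\phi_i(x)^2\le k(x,x)$. We obtain
\[
\E_b\MMD_k(\P_b,\P_*)^2\le(1-\kappa)^{\alpha N}\sup_xk(x,x).
\]
Some $b$ satisfies this bound, and we take $\P=\P_b$ and $\P'=\P_*$. \qed

\end{document}
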